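\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\Eg}{E^{\mathrm{gen}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\title[Limits of cuspidal Eisenstein series]{Quantum Limits of Cuspidal Eisenstein Series on $\GL(n)$}
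\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove quantum unique ergodicity for Eisenstein series on $\SL_n(\Z)\backslash\SL_n(\R)/\SO(n)$ induced from Hecke--Maa{\ss} cusp forms. For a maximal parabolic subgroup with coprime block sizes we obtain the asymptotic formula of Luo--Sarnak type, on and near the unitary axis. It holds without exception for every cusp form on $\GL(n-1)$, and in general outside a set of spectral parameters of finite measure. For prime $n$ we treat all parabolic subgroups. We also find the quantum limits of the scattering states attached to zeros of Rankin--Selberg $L$-functions.
\end{abstract}
\maketitle

\section{Introduction}
A basic question of quantum chaos is where the mass of an eigenfunction goes as its eigenvalue grows. On the modular surface the answer is known for both parts of the spectrum. Hecke--Maa{\ss} cusp forms equidistribute, by the work of Lindenstrauss and Soundararajan \cite{Li,So}. For the continuous spectrum Luo and Sarnak \cite{LS} proved that
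\begin{equation}\label{LS}
\int_A|E(z,1/2+it)|^2\,\frac{dx\,dy}{y^2}\sim\frac6\pi\,\mathrm{area}(A)\log t
\end{equation}
for compact Jordan measurable sets $A$. Petridis, Raulf and Risager \cite{PRR} showed that \eqref{LS} persists at distance $o(1/\log t)$ from the critical line, and they determined the quantum limits of the scattering states.

The proofs in \cite{LS,PRR} rest on the fact that the integral of $|E|^2$ against a cusp form is a product of $L$-functions. For $\SL_n(\Z)$ with $n\ge3$, Zhang \cite{Zh} carried out this strategy for the degenerate Eisenstein series, which is induced from the constant function; see also \cite{CDK}. For Eisenstein series induced from cusp forms no such formula is known, and Zhang singled them out as a much harder problem, tied to shifted convolution sums in higher rank. They are the subject of this paper.

Let $n\ge3$. Let $X=\SL_n(\Z)\backslash\SL_n(\R)$ be the space of unimodular lattices $x\subset\R^n$, with invariant probability measure $dx=d\vol(x)$, and let $Y=X/\SO(n)$. By a \emph{cusp form on $\GL(k)$} we mean the spherical vector in an everywhere unramified cuspidal representation of $\mathrm{PGL}_k$ over $\Q$. We view it as a function of Euclidean lattices of rank $k$ up to similarity. For $k=1$ it is a non-zero constant.

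Write $n=k+l$ with $k\neq l$, and fix cusp forms $f_1$ on $\GL(k)$ and $f_2$ on $\GL(l)$, with representations $\pi_1,\pi_2$. For a primitive sublattice $W\subset x$ of rank $k$ put $f(W)=f_1(W)f_2(x/W)$ and $h(W)=\log\covol W$. The Eisenstein series is the meromorphic continuation of
\begin{equation}\label{E}
E(x,s)=\sum_Wf(W)\,e^{-(n/2+s)h(W)},\qquad \Re s>n/2 .
\end{equation}
Its unitary axis is $\Re s=0$. We scale $f$ so that, for $\psi\in C_c(\R)$,
\begin{equation}\label{norm}
\int_X\sum_W|f(W)|^2e^{-nh(W)}\psi(h(W))\,dx=\int_\R\psi(h)\,dh .
\end{equation}
Interchanging $f_1$ and $f_2$ gives $f^*$ and $E^*$, and the functional equation reads
\begin{equation}\label{FE}
E(x,s)=\phi(s)E^*(x,-s),\qquad\phi(s)=\frac{\xi(s)}{\xi(1+s)},
\end{equation}
where $\xi(s)$ is the completion of $L(s)=L(s,\pi_1\times\tilde\pi_2)$. For $s=\sigma+it$ with $\sigma>0$ let
\[
M(s)=\frac{1-|\phi(s)|^2}{2\sigma}.
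\]
Its limit on the unitary axis is
\[
M(it)=-\frac{\phi'}{\phi}(it)=kl\log t+2\Re\frac{L'}{L}(1+it)+O(1),\qquad t\ge2.
\]
We need to keep $1+s$ away from hypothetical zeros of Siegel type:
\begin{equation}\label{Z}
|1+s-\rho|\gg1/\log|t|\quad\text{for all zeros $\rho$ of $\xi$.}
\end{equation}

\begin{thrm}\label{main}
Assume that $k$ and $l$ are coprime. Let $s=\sigma_t+it$, where $\sigma_t\ge0$, $\sigma_t\to0$ and $t\to\infty$ subject to \eqref{Z}. Then for every compact Jordan measurable $A\subset Y$ of positive volume
\[
\int_A|E(x,s)|^2\,dx\sim\vol(A)\,M(s),
\]
and $M(s)\asymp\min(\log t,1/\sigma_t)$.
\end{thrm}

\begin{remark}\label{remZ}
Condition \eqref{Z} always holds if $\pi_1$ or $\pi_2$ is self-dual \cite[Theorem A.1]{Hu}, in particular if $\min(k,l)\le2$. Thus for every $n\ge3$ and every cusp form on $\GL(n-1)$ the theorem holds with no restriction on $t$.

In general \eqref{Z} holds for all $t$ outside a set of finite Lebesgue measure. Indeed, by the log-free density estimate of \cite[Theorem 1.2]{ST}, only $O(1)$ zeros satisfy $|\Im\rho|\le 2T$ and $\Re\rho>1-2/\log T$. So we need only omit a subset of $[T^{1/2},T]$ of measure $O(1/\log T)$.
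\end{remark}

The method also applies to parabolic subgroups that are not maximal. Let $n=n_1+\dots+n_r$ with $r\ge2$, and fix cusp forms $f_j$ on $\GL(n_j)$. Consider flags $F$ of primitive sublattices $0=W_0\subset\dots\subset W_r=x$ with $W_j/W_{j-1}$ of rank $n_j$. Put $f(F)=\prod f_j(W_j/W_{j-1})$ and $h_j(F)=\log\covol(W_j/W_{j-1})$. For $\lambda\in\C^r$ with $\sum n_j\lambda_j=0$ we have, by continuation,
\[
E(x,\lambda)=\sum_Ff(F)\,e^{-R(h(F))-\lambda\cdot h(F)},\qquad R(h)=\frac12\sum_{j<j'}(n_{j'}h_j-n_jh_{j'}).
\]
For $r=2$ this is \eqref{E} with $s=\lambda_1-\lambda_2$. We let $\lambda$ tend to infinity in regular directions:
\begin{equation}\label{reg}
|\lambda_j-\lambda_{j'}|\gg|\lambda|\qquad(j\ne j').
\end{equation}

\begin{thrm}\label{general}
Assume that the sum of some of the $n_j$ is coprime to $n$. Let $\lambda\in i\R^r$ tend to infinity subject to \eqref{reg}, and suppose that $s=\lambda_j-\lambda_{j'}$ satisfies \eqref{Z} for $\pi_j\times\tilde\pi_{j'}$ whenever $j<j'$. Then for compact Jordan measurable $A,B\subset Y$ of positive volume
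\[
\frac{\int_A|E(x,\lambda)|^2\,dx}{\int_B|E(x,\lambda)|^2\,dx}\to\frac{\vol(A)}{\vol(B)},
\]
and both integrals are of order $(\log|\lambda|)^{r-1}$.
\end{thrm}

For prime $n$ this covers every parabolic subgroup and every choice of cusp forms. The condition on zeros removes at most a set of $\lambda$ of density zero. It removes nothing if at most one $n_j$ exceeds $2$, as is always the case for $n=3$ and $n=5$.

At a fixed distance from the unitary axis equidistribution fails, as it does for $n=2$ by \cite{PRR}. Here we need neither coprimality nor \eqref{Z}.

\begin{thrm}\label{off}
Let $k\ne l$, and let $s=\sigma_t+it$ with $\sigma_t\to\sigma_\infty\in(0,\infty)$ as $t\to\infty$. Then for compact Jordan measurable $A\subset Y$
\[
\int_A|E(x,s)|^2\,dx\to\int_A\sum_W\frac{|f(W)|^2}{(\covol W)^{n+2\sigma_\infty}}\,dx .
\]
\end{thrm}

Each zero $\rho$ of $\xi$ gives a pole of $\phi$ at $\rho-1$. We normalize the corresponding scattering state as in \cite{PRR}, by setting $u_\rho=\lim_{s\to\rho-1}E(\cdot,s)/\phi(s)$.

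\begin{cor}\label{scat}
Let $k\neq l$, and let $\rho$ run through zeros of $\xi$ with $|\Im\rho|\to\infty$ and $\Re\rho\to\beta<1$. Then $|u_\rho|^2dx$ converges weakly to
\[
\sum_{\operatorname{rank}W=l}\frac{|f^*(W)|^2}{(\covol W)^{n+2-2\beta}}\,dx .
\]
In particular the Riemann hypothesis for $L(s,\pi_1\times\tilde\pi_2)$ implies that the scattering states have a single quantum limit.
\end{cor}

\begin{remark}
The proof of Theorem \ref{main} uses no subconvex bound. It has two parts.

The first is a rigidity statement, Proposition \ref{rigid}. Since the cusp forms are fixed, the spectral parameter runs along a wall of the Weyl chamber, and a quantum limit is a priori invariant only under a singular one-parameter subgroup. The classification of measures invariant under the full diagonal group, used by Silberman and Venkatesh \cite{SV} for division algebras of prime degree, therefore does not apply. We count Hecke returns in the manner of Bourgain--Lindenstrauss \cite{BL} and \cite{SV}, but relative to the factor defined by the leafwise measures. The observation that positive entropy relative to this factor forces unipotent invariance is due to Einsiedler and Lindenstrauss \cite{EL2}, who used it for torus actions on forms of $\SL_2$. The Hecke invariance of leafwise measures goes back to \cite{Li}. Hecke operators are used to rule out intermediate subgroups in \cite{SS}.

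The second part shows that no mass escapes. Like the argument of \cite{So}, it exploits the multiplicativity of Fourier coefficients. We apply the Rankin--Selberg method to the Fourier expansion along a shortest vector of the lattice.
\end{remark}

\begin{remark}
Formula \eqref{LS} has been extended to the unit tangent bundle \cite{Ja} and to $\GL(2)$ over various number fields \cite{Ko,Tr,KL}. On surfaces and manifolds with cusps, Eisenstein series away from the unitary axis were studied by Dyatlov \cite{Dy} and Bonthonneau \cite{Bo}, and our proof of Theorem \ref{off} is in the spirit of their work.

We obtain no rate of convergence in Theorems \ref{main} and \ref{general}. We do not treat partitions such as $4=2+2$, where parabolic and symplectic subgroups would have to be excluded as well. Since Hecke operators are essential, the case of a general cofinite Fuchsian group, mentioned as open in \cite{PRR}, is not touched.
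\end{remark}

\section{Proofs}
Put $G=\SL_n(\R)$, $\Gamma=\SL_n(\Z)$ and $K=\SO(n)$. Vectors are rows, and $\Gamma g$ is the lattice $\Z^ng$. Weak convergence refers to compactly supported test functions. It suffices to prove the theorems in this sense, and we pass to subsequences freely. Implied constants may depend on $n$, on the cusp forms and on the constants in the hypotheses. For constant terms, poles and inner products of Eisenstein series we refer to \cite{MW}. The $\pi_j$ are attached to the $f_j$ in such a way that $E(x,s)$ is induced from $\pi_1|\det|^{sl/n}\otimes\pi_2|\det|^{-sk/n}$.

Let $\sys(x)$ be the length of a shortest non-zero vector of $x$. On unimodular lattices, cusp forms satisfy
\begin{equation}\label{decay}
|f_j|+|\nabla f_j|\ll_N\sys^N\quad\text{for every }N\ge0.
\end{equation}
A primitive sublattice $W\subset x$ of rank $j$ is determined by its Pl\"ucker vector in $\wedge^jx$, which has length $\covol W$. Non-zero vectors of $\wedge^jx$ have length $\gg\sys(x)^j$. Hence for $H\ge0$
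\begin{equation}\label{count}
\#\{W:h(W)\le H\}\ll(e^H/\sys(x))^{O(1)},
\end{equation}
and two distinct such $W$ of the same rank span subspaces at distance $\gg(e^H/\sys(x))^{-O(1)}$.

\subsection{Hecke measures}
Let $p$ be a prime. Let $T_p(x)$ be the set of sublattices of $x$ of index $p$, and $T_p^*(x)$ the set of lattices containing $x$ with index $p$. Let $S_p(x)$ be the set of lattices $y$ with $[x:x\cap y]=[y:x\cap y]=p$. After rescaling these are subsets of $X$, of cardinalities $d$, $d$ and $d(d-1)$, where $d=(p^n-1)/(p-1)$. The corresponding summation operators satisfy $T_pT_p^*=S_p+d$. So if the eigenvalues of $T_p$ and $T_p^*$ on a joint eigenfunction both have modulus less than $(d/2)^{1/2}$, that of $S_p$ has modulus at least $d/2$. In every case, some $\cN_p\in\{T_p,T_p^*,S_p\}$ has an eigenvalue $\vartheta$ with
\begin{equation}\label{amp}
|\vartheta|^2\ge|\cN_p|/4 ,
\end{equation}
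where $|\cN_p|$ is the cardinality of $\cN_p(x)$.

Write $\cN_p(\Z^ng)=\{\Z^n\gamma g\}$, where $\gamma$ runs over $|\cN_p|$ elements of $G$. We identify a measure $\mu$ on $X$ with its lift to $G$, and put $\mu^\gamma(B)=\mu(\gamma B)$. A finite measure $\mu$ on $X$ is a \emph{Hecke measure} if for each $p$ there is a choice of $\cN_p$ such that
\begin{equation}\label{H0}
\mu\le\frac4{|\cN_p|}\Big(\sum_\gamma w_\gamma\Big)\sum_\gamma\frac{\mu^\gamma}{w_\gamma}\qquad\text{for all numbers }w_\gamma>0 .
\end{equation}
We use this in the following form. Let $B\subset X$ be a Borel set. Let $w(x,y)$ be a Borel function of $x\in B$ and $y\in\cN_p(x)$ with positive integer values, whose mean over $y$ is at most $C$ for each $x$. Then
\begin{equation}\label{H}
\mu(B)\le4C\int_X\ \sum_{x\in B:\ y\in\cN_p(x)}\frac1{w(x,y)}\,d\mu(y).
\end{equation}
To see this, lift $B$ to a fundamental domain, cut it into countably many pieces on which the weights are constant, apply \eqref{H0} to each piece and fold.

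Let $J$ be the diagonal matrix whose first $k$ diagonal entries are $1$ and whose other entries are $0$. Put $a=\exp(J-\frac kn)\in G$.

\begin{lem}\label{lift}
Let $k$ be the sum of some of the $n_j$. Let $|\lambda|\to\infty$ and $\Re\lambda\to0$, subject to \eqref{reg}. If positive multiples of $|E(x,\lambda)|^2dx$ converge weakly to a finite measure on $Y$, then this measure is the image of an $a$-invariant Hecke measure.
\end{lem}

\begin{proof}
Put $\hbar=1/|\lambda|$. We may assume that $i\hbar\lambda_j\to H_j\in\R$, and that for each $p$ the choice of $\cN_p$ in \eqref{amp} is eventually constant. The $H_j$ are distinct. Let $H$ be the diagonal matrix in which $H_j$ occurs $n_j$ times, with the blocks that add up to $k$ placed first.

We identify $T^*(G/K)$ with the pairs $(g,\Xi)$ modulo $K$, where $\Xi$ is symmetric of trace zero. By the Harish-Chandra isomorphism, for each $m\ge2$ there is a formally self-adjoint invariant differential operator $D_m$, with principal symbol $\tr\Xi^m$, which acts on $E$ by
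\[
\sum_{j\le r}\sum_{b\le n_j}(i\lambda_j+\nu_{j,b})^m .
\]
Here the $\nu_{j,b}$ depend only on $f_j$, and $\sum_b\nu_{j,b}=0$.

Let $\tilde\mu$ be a semiclassical defect measure on $T^*(G/K)$ of the normalized functions $E$; see \cite[Chapter 5]{Zw}. It is $\Gamma$-invariant. As $D_2$ is elliptic, it projects to the given limit. It is supported where $\tr\Xi^m=\tr H^m$ for all $m$. This set is the $G$-orbit $G/K_H$ of $(1,H)$, where $K_H$ is the centralizer of $H$ in $K$.

Choose a real polynomial $q$ with $q'(H)=J$. A real combination of the identity and the $\hbar^mD_m$ has principal symbol $\tr q(\Xi)$. Its eigenvalue on $E$ is $\sum n_jq(i\hbar\lambda_j)+O(\hbar^2)$, which has imaginary part $o(\hbar)$. Hence $\tilde\mu$ is invariant under the Hamiltonian flow of $\tr q(\Xi)$. On $G/K_H$ this flow is right translation by the one-parameter group generated by the gradient $J-\frac kn$ of the symbol at $H$; cf.\ \cite{AS}.

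The defect measure of $E(\gamma\,\cdot)$ is $\tilde\mu^\gamma$. Apply a compactly supported semiclassical pseudodifferential operator to $\vartheta E=\sum_\gamma E(\gamma\,\cdot)$ and take $L^2$ norms. The Cauchy--Schwarz inequality and \eqref{amp} give \eqref{H0} for $\tilde\mu$. Finally we lift $\tilde\mu$ to $G$ by the Haar probability measure of $K_H$, which commutes with $a$.
\end{proof}

\subsection{Rigidity}
In this subsection $0<k<n$ is coprime to $n$, and $\mu$ is an $a$-invariant Hecke measure. Coprimality enters through two remarks.

First, let $W$ be a lattice of rank $w$ in $\R^n$, with $0<w<n$. Expanding its Pl\"ucker vector in the standard basis gives
\[
\covol(Wa^j)^2=\sum_{b\in\Z}c_b\,e^{2j(b-wk/n)},\qquad c_b\ge0,\quad|b-wk/n|\ge1/n .
\]
Therefore
\begin{equation}\label{convex}
\covol(W)^2\le e^{-2N/n}\big(\covol(Wa^N)^2+\covol(Wa^{-N})^2\big).
\end{equation}

Secondly, a simple $\Q$-algebra of $n\times n$ matrices that contains $1$ and preserves a $k$-dimensional subspace of $\C^n$ is a field. Indeed, its degree over its centre divides the dimension of every complex module, and so divides both $k$ and $n$.

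We call two lattices \emph{commensurable} if one contains a non-zero scalar multiple of the other.

\begin{lem}\label{rational}
For $\mu$-almost every $x$, no proper non-zero subspace of $\Q x$ spans a $J$-invariant subspace of $\R^n$, and the algebra $\mathbb F(x)$ of matrices that preserve $\Q x$ and commute with $J$ is equal to $\Q$.
\end{lem}

\begin{proof}
If $W\subset x$ spans a proper non-zero $J$-invariant subspace, only one $c_b$ is non-zero. Then $xa^j$ leaves every compact set as $j\to\infty$ or as $j\to-\infty$. The first claim now follows from Poincar\'e recurrence. Applying it to kernels, we see that $\mathbb F(x)$ is a division algebra, and hence a field by the second remark.

Suppose that $Z=\{x:\mathbb F(x)\cong\mathbb F\}$ has positive measure for some number field $\mathbb F\ne\Q$. The algebra $\mathbb F(x)$ is constant on commensurability classes; let $\cO$ be its ring of integers. Let $Z_p$ be the set of $x\in Z$ whose localization at $p$ is an $\cO$-module. Each $x\in Z$ lies in all but finitely many $Z_p$, so $\mu(Z\setminus Z_p)\to0$. By Chebotarev's theorem there are arbitrarily large $p$ above which $\mathbb F$ has no prime of degree one. For such $p$ there is no $\cO$-module of order $p$.

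Let $x\in Z_p$ and $y\in\cN_p(x)$, not yet rescaled. One of $[x:x\cap y]$ and $[y:x\cap y]$ equals $p$, so $y\in Z\setminus Z_p$. Put
\[
w(x,y)=\#\{x'\in Z_p:y\in\cN_p(x')\}.
\]
If $\cN_p=T_p$, then locally at $p$ the lattice $x$ is the smallest $\cO$-module containing $y$, so $w=1$. The case $T_p^*$ is dual.

Let $\cN_p=S_p$, and let $x'\ne x$ be counted by $w(x,y)$. The lattice $x\cap x'\cap y$ has index at most $p^2$ in $x$. Hence it equals $x\cap x'$, which has index exactly $p^2$ in $x$ and in $x'$. The rank of $x$ over $\cO$ is at most $n/2$. So, given $x$, there are $O(p^{n-2})$ choices for $x\cap x'$, and then $O(p^{n-2})$ choices for $x'$. Given $x$ and $x'$, there are at most $(p+1)^2$ choices for $y=(x\cap y)+(x'\cap y)$. Since $|S_p|\ge p^{2n-2}$, the mean of $w$ is $O(1)$.

In all three cases \eqref{H} gives $\mu(Z_p)\ll\mu(Z\setminus Z_p)$, which is false for large $p$.
\end{proof}

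We use the Hilbert--Schmidt norm on matrices. For a compact set $\Omega\subset X$ put
\begin{align*}
\Omega_N&=\{x:\ x,\ xa^N,\ xa^{-N}\in\Omega\},\\
\mathcal B_N&=\{g\in G:\|a^{-j}ga^j-1\|\le\tfrac12\text{ for }|j|\le N\}.
\end{align*}

\begin{lem}\label{returns}
There is $c=c(n)>0$ with the following property. Let $N$ be large in terms of $\Omega$, let $x\in\Omega_N$, and let $p,q\le P=e^{cN}$ be primes. Then only $O_n(1)$ elements $g\in\mathcal B_N$ satisfy $\cN_p(x)\cap\cN_q(xg)\ne\emptyset$.
\end{lem}

\begin{proof}
Call $\beta\in\End(x)$ \emph{small} if $\|a^{-j}\beta a^j\|\le P^{O(1)}$ for $j=0,\pm N$. Only finitely many exponents $O(1)$ will occur, all depending on $n$ alone, and we choose $c$ small in terms of them.

A non-zero small $\beta$ is invertible. Otherwise $W=x\beta$ has rank strictly between $0$ and $n$. We have $\covol W\gg_\Omega1$, while $Wa^{\pm N}=(xa^{\pm N})(a^{\mp N}\beta a^{\pm N})$ has covolume at most $P^{O(1)}$. This contradicts \eqref{convex}.

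For each $g$ in question there is $\theta>0$ such that $\beta=\theta g$ satisfies
\[
(pq)^2x\subset x\beta\subset x .
\]
Then $\theta\le P^4$, so $\beta$ is small. Let $\mathcal A$ be the unital $\Q$-algebra generated by these $\beta$. It is spanned by words of length at most $n^2$, so it has a basis of small elements $\beta_m$. We claim that $\mathcal A$ is a field.

The matrix $(\tr\beta_m\beta_{m'})$ is integral, with entries at most $P^{O(1)}$. If it were singular, the kernel of the trace form would contain a non-zero small element. This element would be nilpotent, which is impossible. So $\mathcal A$ is semisimple.

By Cramer's rule the centre of $\mathcal A$ has a basis of small elements. Some bounded integral combination $z$ of them generates the centre. A proper factor of the minimal polynomial of $z$, evaluated at $z$, would be small, non-zero and singular. So the centre is a field, and $\mathcal A$ is simple.

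Smallness gives $\|\beta_mJ-J\beta_m\|\le P^{O(1)}e^{-N}$. In a reduced basis of $x$, the linear map $J'\mapsto(\beta_mJ'-J'\beta_m)_m$ has integer coefficients of size at most $P^{O(1)}$. Its non-zero singular values are therefore at least $P^{-O(1)}$. So there is a matrix $J'$ that commutes with $\mathcal A$ and satisfies $\|J'-J\|\le P^{O(1)}e^{-N}$. The generalized eigenspaces of $J'$ with eigenvalues near $1$ add up to an $\mathcal A$-invariant subspace of dimension $k$. This proves the claim.

Each $\beta=\theta g$ is an integer of the field $\mathcal A$ that divides $(pq)^2$, so it generates one of $O_n(1)$ ideals. If $\theta g$ and $\theta'g'$ generate the same ideal, then $\theta=\theta'$, and $g'g^{-1}$ is a unit of $\mathcal A$ whose conjugates have modulus at most $3$. There are $O_n(1)$ such units.
\end{proof}

\begin{prop}\label{rigid}
If $k$ is coprime to $n$, every $a$-invariant Hecke measure is a multiple of $\vol$.
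\end{prop}

\begin{proof}
\emph{Step 1: leafwise measures.} Let $U\cong\R^{k(n-k)}$ be the subgroup of $G$ contracted by $u\mapsto a^{-1}ua$. This map acts on $U$ as the scalar $e^{-1}$. Let $\Phi(x)$ be the leafwise measure of $\mu$ along $U$, a Radon measure on $U$ up to scalars \cite[\S\S6--7]{EL1}. On an $a$-invariant set $X'$ of full measure, $\Phi(xa)$ is the image of $\Phi(x)$ under the contraction. Also $\Phi(xu)$ is the translate of $\Phi(x)$ by $u^{-1}$ whenever $x,xu\in X'$.

After shrinking $X'$ we may assume that
\begin{equation}\label{comm}
\Phi(x)=\Phi(y)\quad\text{for all commensurable }x,y\in X'.
\end{equation}
To see this, let $\gamma\in G$ be proportional to a rational matrix. Then $\mu$ and $\mu^\gamma$ are finite $a$-invariant measures on a finite cover of $X$. The density $\chi$ of $\mu$ with respect to $\mu+\mu^\gamma$ is $a$-invariant. By Hopf's argument it is constant along $U$-orbits outside a null set. Hence $\mu$, $\mu^\gamma$ and $\mu+\mu^\gamma$ have the same leafwise measures almost everywhere on $\{0<\chi<1\}$. Remove from $X'$ the image of the exceptional set, and the images of the $\mu$-null sets $\{\chi=0\}$ and $\gamma\{\chi=1\}$. Doing this for the countably many $\gamma$ gives \eqref{comm}.

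\emph{Step 2: zero relative entropy.} Let $I_x\subset U$ be the closed group of translations that preserve the class $\Phi(x)$. We shall show that $I_x$ is non-trivial almost everywhere. Suppose instead that $X_0=\{x\in X':I_x=\{1\}\}$ has positive measure, and let $\mu_0$ be the normalized restriction of $\mu$ to $X_0$. The map $\Phi$ is injective on the intersection of $X_0$ with any $U$-orbit.

Let $\nu$ be a typical ergodic component of $\mu_0$. By \cite[Proposition 7.44]{EL1} it has a generating partition $\cQ$ of finite entropy such that, outside a null set, each atom of $\cQ^+=\bigvee_{j\ge1}\cQ a^{-j}$ lies in a single $U$-orbit. Then $\cQ^+$ and $\Phi$ together separate points. So the entropy $H_\nu(\cQ\mid\cQ^+\vee\Phi)$ of $\nu$ relative to the factor $\Phi$ vanishes. In other words, $\nu$ and $\Phi_*\nu$ have the same entropy, which is at most $\dim U$. Integrating over $\nu$, we find that $\mu_0$ and $\Phi_*\mu_0$ have the same finite entropy. Hence every partition $\cP$ of finite entropy satisfies
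\begin{equation}\label{zero}
H_{\mu_0}(\cP_N\mid\Phi)=o(N),\qquad\cP_N=\bigvee_{|j|\le N}\cP a^{-j}.
\end{equation}

We choose $\cP$ by Ma\~n\'e's construction. Take a compact $\Omega$ with $\mu_0(\Omega)>0.9$. Take $\delta<1/2$ such that $g\mapsto xg$ is injective on $\|g-1\|\le\delta$ for all $x\in\Omega$. Cut the set of points of $\Omega$ with first return time $j$ into $e^{O(j)}$ pieces, so that any two points of a piece satisfy $x'=xg$ with $\|g-1\|\le\delta e^{-j}$. Let $\cP$ consist of these pieces and $X\setminus\Omega$. Its entropy is finite, because the return time is integrable.

If $x,x'\in\Omega_N$ lie in the same cell of $\cP_N$, then $x'\in x\mathcal B_N$. Indeed, starting at time $-N$, the displacement stays at most $\delta$ from one visit to $\Omega$ until the next. At that visit it coincides, by injectivity, with the smaller displacement provided by $\cP$.

\emph{Step 3: Hecke returns.} Let $B$ be the set of $x\in X_0\cap\Omega_N$ whose cell in $\cP_N$ has conditional probability at least $e^{-cN/2}$, given the value $\Phi(x)$. By \eqref{zero} and Markov's inequality, $\mu_0(B)>1/2$ for large $N$. The points of $B$ with a given value of $\Phi$ lie in at most $e^{cN/2}$ cells. By \eqref{comm}, so do the points of $B$ in a given commensurability class.

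Let $P=e^{cN}$, and let $p,q$ denote primes in $(P/2,P]$. For $x\in B$ and $y\in\cN_p(x)$ put
\[
w(x,y)=\#\{(x',q):\ x'\in B\text{ lies in the cell of }x,\ \ y\in\cN_q(x')\}.
\]
If $q\ne p$, then $\cN_p(x)\cap\cN_q(x')$ has at most one element: up to scaling, such a lattice agrees with $x$ away from $p$ and with $x'$ at $p$. So Lemma \ref{returns} gives
\[
\sum_{y\in\cN_p(x)}w(x,y)\ll|\cN_p|+P\ll|\cN_p| .
\]
Now apply \eqref{H} and sum over $p$. For fixed $y$, each cell contributes at most $1$ to the resulting integrand, and at most $e^{cN/2}$ cells contribute. Thus
\[
\frac P{\log P}\,\mu(B)\ll e^{cN/2}\mu(X),
\]
which is false for large $N$. Hence $I_x\ne\{1\}$ almost everywhere.

\emph{Step 4: unipotent invariance.} Passing from $x$ to $xa$ divides by $e$ the distance from the identity component of $I_x$ to its other components. By Poincar\'e recurrence, $I_x$ is therefore a linear subspace of $U$. Translation by $I_x$ multiplies the leafwise measure by the exponential of a linear form, and this form vanishes by the same argument. As $I_{xa}=I_x$, almost every ergodic component $\nu$ of $\mu$ is invariant under a one-parameter subgroup $V\subset U$. This subgroup is normalized by $a$.

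By Ratner's theorem \cite{Ra}, each orbit $xV$ is equidistributed in a closed orbit $xL_x$ of finite volume, where $L_x\supset V$ is connected. The Lie algebra $\mathfrak l_x$ of $L_x$ is rational with respect to $\Q x$, by \cite[Proposition 3.2]{Sh}. We have $\mathfrak l_{xa^j}=a^{-j}\mathfrak l_xa^j$, and this sequence converges in the Grassmannian to a subspace normalized by $a$. So recurrence shows that $J$ normalizes $\mathfrak l_x$ for $\nu$-almost every $x$.

Let $\mathbf N$ be the identity component of the normalizer of $\mathfrak l_x$ in $\GL(\Q x)$. Its Lie algebra contains $J$. By Lemma \ref{rational} it acts irreducibly on $\Q x$ with commutant $\Q$. It is therefore absolutely irreducible, and so reductive. A theorem of Serre \cite[Proposition 5]{Se} states that a connected reductive subgroup of $\GL_n(\C)$ which acts irreducibly and contains $\exp(\C J)$, where $J$ is an idempotent of rank coprime to $n$, equals $\GL_n(\C)$. Hence $\mathfrak l_x$ is a non-zero ideal of $\mathfrak{sl}_n(\R)$, and $L_x=G$. Thus $\nu$-almost every $V$-orbit is equidistributed in $X$, and $\nu=\vol$.
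\end{proof}

\subsection{The scattering coefficient}
The function $\xi$ is entire of order one and satisfies $|\xi(z)|=|\xi(1-\bar z)|$. Its zeros $\rho=\beta+i\gamma$ lie in $0<\beta<1$; see \cite[\S2]{ST} and \cite{Shd}. In Theorem \ref{general} two of the representations may coincide. For such a pair we replace $\xi(z)$ by $z(z-1)\xi(z)$, which changes $\phi$ by a factor $1+O(1/t)$.

Writing $\pi_{j,p}$ for the Satake parameters, we have the Chebyshev bound \cite[\S2]{ST}
\begin{equation}\label{cheb}
\sum_{p^m\le z}|\tr\pi_{j,p}^m|^2\log p\ll z .
\end{equation}
Put $\eta=1/\log t$ and
\[
Q(s)=\sum_\rho\frac{1-\beta}{|1+s-\rho|^2}.
\]

\begin{lem}\label{Lfun}
For $|\sigma|\le1$ and large $t$ we have
\begin{equation}\label{blaschke}
|\phi(s)|^2=\prod_\rho\Big(1-\frac{4\sigma(1-\beta)}{|1+s-\rho|^2}\Big),\qquad Q(s)\gg\log t .
\end{equation}
If moreover $\sigma=O(\eta)$ and \eqref{Z} holds, then $Q(s)\ll\log t$, and $|L(1+s+u)|\ll|L(1+s)|$ for real $u=O(\eta)$.
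\end{lem}

\begin{proof}
The Hadamard factorization and the functional equation give
\[
\Re\frac{\xi'}{\xi}(z)=\sum_\rho\Re\frac1{z-\rho},\qquad
\Big|\frac{\xi(1+s+u)}{\xi(1+s)}\Big|^2=\prod_\rho\Big(1+\frac{2u(1+\sigma-\beta)+u^2}{|1+s-\rho|^2}\Big)
\]
for real $u$. The choice $u=-2\sigma$ gives the product in \eqref{blaschke}.

Stirling's formula at $z=2+it$ gives $\sum_\rho(1+(t-\gamma)^2)^{-1}\gg\log t$. By symmetry the same holds for the sum over zeros with $\beta\le1/2$. Hence $Q(s)\gg\log t$.

At $z=1+\eta+it$, Stirling's formula and \eqref{cheb} give $\xi'/\xi(z)\ll\log t$. Under the additional hypotheses $|z-\rho|\ll|1+s-\rho|$, and so
\[
\sum_\rho\frac{1-\beta+\eta}{|1+s-\rho|^2}\ll\log t .
\]
This bounds $Q(s)$, and it shows that the product above is $O(1)$ for $u=O(\eta)$. The gamma factors change by a bounded factor under such a shift.
\end{proof}

For $0<\sigma\le1$ the product formula gives $(1-e^{-4\sigma Q(s)})/2\sigma\le M(s)\le2Q(s)$, and $M(it)=2Q(it)$. Hence
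\begin{equation}\label{Msize}
\begin{aligned}
M(s)&\asymp\log t&&\text{if $0\le\sigma\ll\eta$ and \eqref{Z} holds},\\
M(s)&\sim1/(2\sigma)&&\text{if $\sigma\le 1$ and $\sigma\log t\to\infty$}.
\end{aligned}
\end{equation}

\subsection{The constant terms in the cusp}
In this subsection and the next, $k\ne l$, $0\le\sigma\ll\eta$, and \eqref{Z} holds. The only proper parabolic subgroups along which $E(x,s)$ has a non-zero constant term are the stabilizers of sublattices $W$ of rank $k$ or $l$. These constant terms are
\[
E_W=f(W)e^{-(n/2+s)h(W)}\quad\text{and}\quad E_W=\phi(s)f^*(W)e^{-(n/2-s)h(W)},
\]
respectively. So for a large fixed $\tau$, Arthur's truncation of $E$ is
\[
\Lambda E(x)=E(x,s)-\sum_{h(W)<-\tau}E_W .
\]
Since $|\phi(s)|\le1$, the difference $E-\Lambda E$ is bounded on compact sets, uniformly in $t$. By duality $f^*$ also satisfies \eqref{norm}, and the Maa{\ss}--Selberg relation \cite[\S4]{Ar} reads
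\begin{equation}\label{MS}
\int_X|\Lambda E|^2dx=\frac{e^{2\sigma\tau}-|\phi(s)|^2e^{-2\sigma\tau}}{2\sigma}=M(s)+O(1),
\end{equation}
with the limiting value at $\sigma=0$.

Let $v\in x$ be non-zero. We expand $E$ in a Fourier series along the stabilizer of the line $\Q v$, following Piatetski-Shapiro and Shalika, but we keep the trivial character at each of the $n-1$ steps; see \cite[\S4]{IY}. The trivial character at step $j$ contributes a sum over the primitive sublattices $W\ni v$ of rank $j$. Each summand is the full Whittaker expansion, in the $\GL(j)$ variable, of the constant term along $W$. Our constant terms are cuspidal in this variable, so that expansion equals $E_W$. Hence
\begin{equation}\label{fourier}
E(x,s)=\Eg(x,v)+\sum_{W\ni v}E_W ,
\end{equation}
where $\Eg$ is the usual sum of mirabolic translates of the Whittaker function of $E$.

\begin{lem}\label{const}
If $v$ is a shortest vector of $x$, then $\Lambda E(x)=\Eg(x,v)+O(1)$, uniformly in $x$ and $t$.
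\end{lem}

\begin{proof}
By \eqref{fourier},
\[
\Lambda E(x)-\Eg(x,v)=\sum_{W\ni v,\ h(W)\ge-\tau}E_W-\sum_{W\not\ni v,\ h(W)<-\tau}E_W .
\]
Let $W$ have rank $j$, and put $h=h(W)$. In the first sum $W$ contains $v$. So, rescaled to covolume one, $W$ has a vector of length $|v|e^{-h/j}$. In the second sum the image of $v$ in $x/W$ is non-zero. So, rescaled to covolume one, $x/W$ has a non-zero vector of length at most $|v|e^{h/(n-j)}$. In both cases \eqref{decay} gives
\[
E_W\ll_Ne^{n|h|}\big(|v|e^{-|h|/n}\big)^N .
\]
As $|v|=\sys(x)\ll1$, both sums are $O(1)$ by \eqref{count}.
\end{proof}

\subsection{The generic terms in the cusp}
For $y>0$ put
\[
I(y)=\int_X\sum_{0\ne v\in x}|\Eg(x,v)|^2\exp(-\pi|v|^2y^{2/n})\,dx .
\]

\begin{lem}\label{generic}
For $y\ge1$ we have $I(y)\ll y^{-1/2}\log t$.
\end{lem}

\begin{proof}
Let $\Pi$ be the representation induced from $\pi_1|\det|^{sl/n}\otimes\pi_2|\det|^{-sk/n}$. Up to a constant independent of $s$, the Whittaker function of $E$ is $\xi(1+s)^{-1}$ times the product of the normalized spherical Whittaker functions of $\Pi$; see \cite{Shd}. We apply the Rankin--Selberg unfolding to $\Eg$, which amounts to Parseval's identity at each step of its expansion. The local integrals are computed in \cite{JS} at the primes and in \cite{St} at infinity. For $\Re w$ large the result is
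\[
\int_0^\infty I(y)y^w\frac{dy}y=c_0\,\frac{\mathcal G(w)D(w)}{|L(1+s)|^2},\qquad
\mathcal G(w)=\frac{L_\infty(w,\Pi\times\bar\Pi)}{|L_\infty(1+s,\pi_1\times\tilde\pi_2)|^2},
\]
with $c_0$ independent of $s$. Here, with $\sigma'=\sigma(l-k)/n$,
\begin{align*}
D(w)=L(w,\Pi\times\bar\Pi)={}&L(w+2\sigma l/n,\pi_1\times\tilde\pi_1)\,L(w-2\sigma k/n,\pi_2\times\tilde\pi_2)\\
&\times L(w+\sigma'+it,\pi_1\times\tilde\pi_2)\,L(w+\sigma'-it,\tilde\pi_1\times\pi_2).
\end{align*}
Write $D(w)=\sum\alpha(m)m^{-w}$. Since $\log D(w)=\sum_{p,j}|\tr\Pi_p^j|^2/(jp^{jw})$, we have $\alpha(m)\ge0$.

The archimedean parameters of $\pi_1$ and $\pi_2$ have real parts of modulus less than $1/2$. So there is a fixed $\delta\in(0,1/2)$ such that $\mathcal G$ is holomorphic for $\Re w\ge1-2\delta$ when $t$ is large. Put $C=t^{kl}$. Stirling's formula gives
\[
\mathcal G(w)\ll C^{\Re w-1}e^{-|\Im w|},\qquad1-\delta\le\Re w\le2 .
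\]
Indeed, the $2kl$ gamma factors that involve $t$, divided by the denominator, contribute $\ll C^{\Re w-1}(1+|w|)^{O(1)}$, because $t^\sigma\ll1$. The other $k^2+l^2\ge5$ factors supply the exponential decay. We invert the Mellin transform term by term, using the line $\Re w=1-\delta$ for $m\le C$ and the line $\Re w=2$ for $m>C$. For $y\ge1$ this gives
\begin{equation}\label{Ibound}
I(y)\ll\frac{y^{-1/2}}{C|L(1+s)|^2}\sum_m\alpha(m)\min\big((m/C)^{\delta-1},(m/C)^{-2}\big).
\end{equation}

We estimate the sum by the classical device for non-negative multiplicative functions \cite[Theorem 01]{HT}. Let $b(m)=\alpha(m)m^{-2\sigma}$. Then $b(m)\log m$ is the Dirichlet convolution of $b$ with the function on prime powers
\[
p^j\mapsto p^{-2\sigma j}|\tr\Pi_p^j|^2\log p\le2\big(|\tr\pi_{1,p}^j|^2+|\tr\pi_{2,p}^j|^2\big)\log p .
\]
Using \eqref{cheb} and $\log(ez)\le\log m+z/m$, we get for $z\ge1$
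\[
\log(ez)\sum_{m\le z}b(m)\ll z\sum_{m\le z}\frac{b(m)}m\le z^{1+\eta}D(1+\eta+2\sigma).
\]
With $\eta'=\eta+2\sigma\asymp\eta$, it follows that
\[
\sum_{m\le z}\alpha(m)\ll\frac{z^{1+\eta'}}{\log(ez)}D(1+\eta').
\]
Summing dyadically, we find that the sum in \eqref{Ibound} is $\ll CD(1+\eta')/\log t$. Finally, the first two factors of $D(1+\eta')$ are each $O(\log t)$. By Lemma \ref{Lfun}, the product of the other two is $|L(1+\eta'+\sigma'+it)|^2\ll|L(1+s)|^2$.
\end{proof}

\subsection{Incomplete Eisenstein series}
We return to a general partition. Let $f_0(F)$ be either $f(F)$, or $f(F)$ times a smooth compactly supported function of the similarity classes of the lattices $W_j/W_{j-1}$. For a function $\psi$ on $\{h\in\R^r:\sum h_j=0\}$ and for $\lambda\in i\R^r$ put
\[
\Theta_\psi(x)=\sum_Ff_0(F)\,\psi(h(F))\,e^{-R(h(F))-\lambda\cdot h(F)} .
\]
Unfolding defines measures $\omega_h$ on $Y$, all of the same finite mass, such that
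\[
\int_Xg(x)\sum_F|f_0(F)|^2e^{-2R(h(F))}\psi(h(F))\,dx=\int\psi(h)\,\omega_h(g)\,dh .
\]
The measure $\omega_h$ is an average of closed horospheres. These are expanded as $h\to\infty$ along a ray in the cone
\begin{equation}\label{cone}
h_1/n_1>\dots>h_r/n_r .
\end{equation}
Expanding horospheres equidistribute \cite[Proposition 2.2.1]{KM}. So along such a ray $\omega_h(g)\to\omega_0(1)\int g\,dx$ for bounded continuous $g$.

\begin{lem}\label{orth}
Let $\lambda\in i\R^r$ satisfy \eqref{reg}, and let $H\ge1$. Let $\psi$ be smooth and supported in $|h|\le H$, with $|\psi|+|\nabla\psi|\ll e^{O(H)}$. If $g$ is a smooth function on $Y$ with $g$ and $\nabla g$ bounded, then
\[
\int_Xg\,|\Theta_\psi|^2dx=\int|\psi(h)|^2\omega_h(g)\,dh+O_g\big(e^{O(H)}/|\lambda|\big).
\]
\end{lem}

\begin{proof}
Expand the square. The terms with $F=F'$ give the main term. Each of the other terms has the form $b\,e^{-i|\lambda|\varphi}$, with the real phase
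\[
\varphi=\frac{\lambda\cdot(h(F)-h(F'))}{i|\lambda|}.
\]
Let $P_j$ be the orthogonal projection onto the orthogonal complement of $\R W_{j-1}$ in $\R W_j$. The derivative of $h_j(F)$ in a direction $\Xi\in\mathfrak{sl}_n(\R)$ is $\tr(P_j\Xi)$, and its second derivatives are bounded. Thus $\nabla\varphi$ is the difference of the symmetric matrices $\sum_j\lambda_jP_j/(i|\lambda|)$ attached to $F$ and $F'$. Their distinct eigenvalues are separated, by \eqref{reg}. So the remark after \eqref{count} gives
\[
|\nabla\varphi|\gg\max_j\|P_j-P_j'\|\gg(e^H/\sys(x))^{-O(1)} .
\]
A shortest vector of $x$ has non-zero image in some $W_j/W_{j-1}$. Hence, by \eqref{decay},
\[
|b|+|\nabla b|\ll_Ne^{O(H)}\min\big(1,(e^H\sys(x))^N\big).
\]
Take $N$ large and sum over the pairs $F\ne F'$, using \eqref{count}. We find that the vector fields $b\,\nabla\varphi/|\nabla\varphi|^2$ and their divergences have total size $\ll e^{O(H)}$, uniformly on $X$. Since $X$ is complete and has finite volume, we may integrate by parts once. This gives the error term.
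\end{proof}

\begin{lem}\label{size}
Let $\lambda\in i\R^r$ be large and satisfy \eqref{reg} and the condition on zeros in Theorem \ref{general}. Then
\begin{equation}\label{upper}
\int_{\sys(x)\ge|\lambda|^{-1/4}}|E(x,\lambda)|^2dx\ll(\log|\lambda|)^{r-1},
\end{equation}
and there is a fixed compact set over which the integral is $\gg(\log|\lambda|)^{r-1}$.
\end{lem}

\begin{proof}
Let $\Lambda^T$ be Arthur's truncation, where $T$ is $\log|\lambda|$ times half the sum of the positive coroots. It does not change $E$ on the region in \eqref{upper}. Fix $\zeta\in\R^r$ with distinct entries and $\sum n_j\zeta_j=0$, and put
\[
\Psi(z)=\big\langle\Lambda^TE(\cdot,\lambda+z\zeta),\Lambda^TE(\cdot,\lambda)\big\rangle .
\]
The intertwining operators act on $f$ by permuting its factors and multiplying by products of the functions $\phi$ attached to the pairs $\pi_j\times\tilde\pi_{j'}$. By Lemma \ref{Lfun} these products are holomorphic and bounded for $|z|\le2\epsilon$, where $\epsilon$ is a small multiple of $1/\log|\lambda|$. The poles of $E$ are poles of its constant terms, so $\Psi$ is holomorphic on this disc.

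The Maa{\ss}--Selberg relation \cite[\S4]{Ar} expresses $\Psi(z)$ as a sum of $O(1)$ terms, indexed by pairs of permutations $w,w'$ of the blocks. Put $\kappa=w(\lambda+z\zeta)+w'\bar\lambda$. Each term is a constant multiple of a product of functions $\phi$ and their conjugates, times
\[
e^{\kappa(T)}\prod_{j<r}(\kappa_j-\kappa_{j+1})^{-1}.
\]
The exponential is bounded on the disc. Each $\kappa_j-\kappa_{j+1}$ is an affine function of $z$ with a fixed non-zero slope. So on some circle $|z|=\epsilon'\in[\epsilon,2\epsilon]$ all these factors have modulus $\gg\epsilon$. The maximum principle gives $\Psi(0)\ll\epsilon^{1-r}$, which proves \eqref{upper}.

For the lower bound, let $f_0\not\equiv0$ be $f$ times a non-negative compactly supported cutoff. Fix a smooth $\psi_0\ge0$, not identically zero, with compact support in the cone \eqref{cone} and in $|h|\le1$. Put $\psi(h)=\psi_0(h/H)$ with $H=\delta\log|\lambda|$. For a small fixed $\delta$ the error in Lemma \ref{orth} is $o(1)$, and $\Theta_\psi$ is supported in the region of \eqref{upper}.

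Unfold $\langle E,\Theta_\psi\rangle$ and insert the constant term of $E$. The identity permutation contributes a fixed positive multiple of $H^{r-1}$. Any other permutation $w$ contributes a bounded multiple of $\int\psi(h)e^{(\lambda-w\lambda)\cdot h}dh$, which is $o(1)$ by \eqref{reg}.

Now let $0\le g\le1$ be smooth and compactly supported, with $\int(1-g)\,dx<\varepsilon$. For large $\lambda$, Lemma \ref{orth} and dominated convergence give
\[
\int|\Theta_\psi|^2dx\ll H^{r-1},\qquad\int(1-g)|\Theta_\psi|^2dx\ll\varepsilon H^{r-1}.
\]
Write $1=g+(1-g)$ in $\langle E,\Theta_\psi\rangle$. The Cauchy--Schwarz inequality and \eqref{upper} give
\[
H^{(r-1)/2}\ll\Big(\int g|E|^2dx\Big)^{1/2}+\varepsilon^{1/2}(\log|\lambda|)^{(r-1)/2},
\]
with a constant independent of $\varepsilon$. Taking $\varepsilon$ small completes the proof.
\end{proof}

We can now prove the results stated in the introduction.

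\begin{proof}[Proof of Theorem \ref{off}]
We assume only that $\sigma=\sigma_t$ is bounded and that $\sigma\log t\to\infty$. We claim that for smooth compactly supported $g\ge0$
\begin{equation}\label{offformula}
\int_Xg\,|E(x,s)|^2dx=\int_\R e^{-2\sigma h}\omega_h(g)\,dh+o(1/\sigma).
\end{equation}
Here $f_0=f$ and $h=h_1$. The $\omega_h$ are probability measures by \eqref{norm}, and $\omega_h(g)=0$ when $h$ is large and negative.

Form $\Theta_\psi$ with $\lambda_1-\lambda_2=it$. Since $f$ is cuspidal and $k\ne l$, unfolding gives $\|\Theta_\psi\|_{L^2(X)}=\|\psi\|_{L^2(\R)}$; see \cite[II.2.1]{MW}. This extends $\Theta$ to all $\psi\in L^2(\R)$.

Choose $H=o(\log t)$ with $\sigma H\to\infty$. Let $0\le\chi\le1$ be smooth with bounded derivative, equal to $1$ for $|h|\le H-1$, and supported in $|h|\le H$. Put
\[
\psi_1=\chi e^{-\sigma h},\qquad\psi_2=(1-\chi)\mathbf 1_{h>0}\,e^{-\sigma h}.
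\]
For large $H$ we have $E=\Theta_{\psi_1}+\Theta_{\psi_2}$ on the support of $g$. This is clear for $\Re s>n/2$. It extends to $\Re s>0$, because the right side is a holomorphic function of $s$ with values in $L^2(X)$. Now $\|\psi_2\|^2=o(1/\sigma)$, and Lemma \ref{orth} applies to $\psi_1$ with error $o(1)$. This proves \eqref{offformula}.

If $\sigma\to\sigma_\infty>0$, the theorem follows from the definition of $\omega_h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\sigma_t\log t$ either tends to infinity or is bounded. In both cases the size of $M(s)$ is given by \eqref{Msize}.

In the first case $\omega_h(g)\to\int g\,dx$ as $h\to\infty$. So the right side of \eqref{offformula} is $(\int g\,dx+o(1))/(2\sigma_t)$, and the theorem follows from \eqref{Msize}.

In the second case, Lemmas \ref{const} and \ref{generic} give, for $0<\varepsilon\le1$,
\[
\int_{\sys(x)<\varepsilon}|\Lambda E|^2dx\ll I(\varepsilon^{-n})+1\ll\varepsilon^{n/2}M(s)+1 .
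\]
By \eqref{MS} and Mahler's criterion, every weak limit of $|\Lambda E|^2dx/M(s)$ is a probability measure. The measures $|E|^2dx/M(s)$ have the same weak limits, since $E-\Lambda E$ is bounded on compact sets. By Lemma \ref{lift} and Proposition \ref{rigid}, each limit equals $\vol$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemma \ref{size} the measures $|E|^2dx/(\log|\lambda|)^{r-1}$ are locally bounded, and the total masses of their weak limits lie between two positive constants. Let $k$ be a sum of some of the $n_j$ that is coprime to $n$. By Lemma \ref{lift} and Proposition \ref{rigid}, each limit is a multiple of $\vol$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scat}]
By \eqref{FE} we have $u_\rho=E^*(\cdot,1-\rho)$. Theorem \ref{off} also holds for $t\to-\infty$, by complex conjugation. We apply it to $E^*$ with $\sigma_\infty=1-\beta$.
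\end{proof}

\end{document}
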